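\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Quasi-isometric rigidity for outer automorphism groups of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group whose Grushko decomposition has at least four infinite cyclic factors, and suppose that $\Out(G)$ is finitely generated. We prove that every quasi-isometry of $\Out(G)$ is at finite distance from a commensuration, and that every finitely generated group quasi-isometric to $\Out(G)$ is virtually isomorphic to it. Nothing further is assumed about the other factors of $G$. In particular, the mapping class group of a closed orientable $3$-manifold with at least four $S^2\times S^1$ summands is quasi-isometrically rigid. The main step is a unique continuation theorem for quasi-isometries.
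\end{abstract}

\section{Introduction}

This paper concerns the large-scale geometry of $\Out(G)$ when $G$ is a free product. Our aim is an analog of the rigidity theorem for mapping class groups of surfaces (\cite{BKMM}, see also \cite{Ham}). Apart from a few small cases, that theorem says that every quasi-isometry of a mapping class group is close to a left translation. Its proof uses the distance formula of Masur and Minsky and an analysis of flats of top dimension. We have neither tool at our disposal. No comparable distance formula is known for $\Out(G)$. Moreover $\Out(G)$ contains copies of the free factors of $G$, which may be arbitrary finitely generated groups, so there need be no bound on the dimension of its flats.

We first describe the groups to be considered. Let $G$ be a finitely generated group with Grushko decomposition
$$G=A_1*\dots*A_k*F(x_1,\dots,x_r),\qquad k\geq 0.$$
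Choose finitely generated subgroups $O_i\subset\Out(A_i)$, with preimages $\hat O_i\subset\Aut(A_i)$. An automorphism of $G$ is {\em admissible} if its restriction to each $A_i$ is an element of $\hat O_i$ followed by a conjugation in $G$. Throughout the paper, $\Ga\subset\Out(G)$ denotes the group of admissible outer automorphisms. It is finitely generated. Examples include:

A. A finite index subgroup of $\Out(G)$, whenever $\Out(G)$ is finitely generated (take $O_i=\Out(A_i)$). This covers torsion-free hyperbolic groups $G$, right-angled Artin groups, and fundamental groups of closed orientable $3$-manifolds.

B. The Fouxe-Rabinovitch group of any finitely generated group $G$ (take $O_i$ trivial).

\begin{theorem}\label{main}
Suppose that $r\geq4$. Then:

1. Every quasi-isometry of $\Ga$ is at finite distance from an isomorphism between finite index subgroups of $\Ga$.

2. If a finitely generated group $\Lambda$ is quasi-isometric to $\Ga$, then a finite index subgroup of $\Lambda$ admits a homomorphism to $\Ga$ with finite kernel and finite index image.
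\end{theorem}

\begin{corollary}\label{3mfd}
Let $M$ be a closed orientable $3$-manifold with at least four $S^2\times S^1$ summands. Then every finitely generated group quasi-isometric to the mapping class group $\Mod(M)$ is isomorphic to $\Mod(M)$, up to finite index subgroups and finite kernels.
\end{corollary}

The rigidity of $\Ga$ is not inherited from $G$ or from its factors. The quasi-isometry type of $G$ only remembers the quasi-isometry types of its one-ended factors \cite{PW}. Some hypothesis on the decomposition is needed: if $A_1$ is a closed hyperbolic $3$-manifold group, then $\Out(A_1*\Z)$ is virtually $A_1\times A_1$, and both assertions fail. We do not treat the case $r\leq3$, and we do not compute the abstract commensurator of $\Ga$.

Theorem \ref{main} follows by a pigeonhole argument from the next statement.

\begin{theorem}[Unique continuation]\label{uc}
Suppose that $r\geq4$. For every $L$ there are $R$ and $D$ with the following property. If an $L$-quasi-isometry $\theta$ of $\Ga$ satisfies $d(\theta(g),g)\leq L$ on the ball of radius $R$ about $1$, then $d(\theta(g),g)\leq D$ for all $g\in\Ga$.
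\end{theorem}

The closest earlier results concern free groups and free products of finite groups. Farb and Handel \cite{FH} computed the abstract commensurator of $\Out(F_n)$. Horbez and Wade \cite{HW} gave another proof, based on the products of twist groups which we also use, and Guerch \cite{Gue} treated free products of groups of order two. Guirardel and Horbez \cite{GH} proved that $\Out(F_n)$ is rigid for measure equivalence. On the geometric side, Handel and Mosher \cite{HM} showed that stabilizers of free splittings are undistorted in $\Out(F_n)$, and thickness was established in \cite{BDM,Das}. We know of no quasi-isometric rigidity theorem in the literature for the groups in Theorem \ref{main}.

Several of our tools have precedents. Lemma \ref{turning} combines the retraction of \cite{HM} with an idea from Mitra's ladder construction \cite{Mit}. Our twisting function is a version of the relative twisting of Clay and Pettet \cite{CP}; the principle that twisting about a long loop is slow appears in \cite{QR}. The study of quasi-isometries through intersections of flats in asymptotic cones goes back to \cite{KL,KKL}. Functions on the cone which are locally constant off a product region appear in \cite{BM}, and our generic flats resemble the Morse quasiflats of \cite{HKS}. The algebra in section \ref{proofs} is modelled on von Staudt's constructions in projective geometry; compare also \cite{AL}.

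Here is the idea of the proof of Theorem \ref{uc}. Write $G=A*\langle x\rangle$. The automorphisms $x\mapsto a^{-1}xb$ form a subgroup $A\times A\subset\Ga$. For a suitable $w\in A$, twisting about $w$ defines a Lipschitz function on $\Ga$ which varies very slowly far from $\langle w\rangle\times A$. In the asymptotic cone this function is locally constant off a set $\R\times Q$. A separation argument in the plane shows that its pullback by any bilipschitz homeomorphism depends on only one variable on certain flats. It follows that a quasi-isometry which is close to the identity on a large ball coarsely preserves the factors of $A\times A$. The class of subgroups with this property is closed under intersections and commensurators. Using these two operations we produce, from finitely many subgroups, a conjugation invariant family which determines the points of $\Ga$ up to finite ambiguity. At no stage do we classify quasiflats, which is why the factors $A_i$ may be arbitrary.

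\head{Organization of the paper.} Sections \ref{geom} and \ref{group} contain preliminaries. In section \ref{twisting} we prove two metric estimates in $\Ga$. Section \ref{cone} studies the asymptotic cone, and section \ref{rigid} proves unique continuation for twist groups. Theorems \ref{main} and \ref{uc} are proved in section \ref{proofs}. Section \ref{appl} contains applications.

\head{Suggestions to the reader.} On a first reading one may take $k=0$. Only the statements of Lemmas \ref{turning} and \ref{tau}, and formula (\ref{product}), are needed from section \ref{twisting}. From now on we assume that $r\geq4$.

\section{Geometric preliminaries}\label{geom}

{\bf Quasi-isometries.} Finitely generated groups carry left-invariant word metrics. An {\em $L$-quasi-isometry} is an $(L,L)$-quasi-isometric embedding with $L$-dense image. The constants of its quasi-inverse depend only on $L$. We write $\QI(\Ga)$ for the group of quasi-isometries modulo finite distance.

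For subsets of $\Ga$, we write $X\sim X'$ if their Hausdorff distance is finite. Subgroups satisfy $H\sim H'$ if and only if they are commensurable. Since $gH\sim gHg^{-1}$, the commensurator of $H$ in $\Ga$ is
$$\Comm(H)=\{g\in\Ga\mid gH\sim H\}.$$
The intersection of finite neighborhoods of $H$ and $H'$ lies in a finite neighborhood of $H\cap H'$ \cite[Lemma 2.2]{MSW}. So if a quasi-isometry satisfies $\theta(H)\sim H$ and $\theta(H')\sim H'$, then $\theta(H\cap H')\sim H\cap H'$.

\head{Asymptotic cones.} Fix a nonprincipal ultrafilter. Given $m_n\to\infty$, the asymptotic cone $\C$ is the ultralimit of $(\Ga,d/m_n)$, based at $1$. It is a geodesic space. A sequence of $L$-quasi-isometries with $d(1,\theta_n(1))=O(m_n)$ induces an $L$-bilipschitz homeomorphism of $\C$. A Lipschitz function on $\Ga$, divided by $m_n$, induces a Lipschitz function on $\C$.

We will often use the following remark. If a function is constant near each point of a separable set, then it takes only countably many values on that set.

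\head{Plane topology.} Borsuk's theorem says that if $q$ lies in a bounded complementary component of a compact set $X\subset\R^2$, then the inclusion $X\to\R^2-\{q\}$ is not null-homotopic \cite[Ch.~VI]{HuW}. We also use invariance of domain, which implies that the product of a tripod and an interval does not embed in $\R^2$.

\section{Group theoretic preliminaries}\label{group}

{\bf Free products.} Free factors are malnormal. By the normal form theorem, an automorphism of $B*\langle x\rangle$ which preserves $B$ sends $x$ to $bx^{\pm1}b'$ for some $b,b'\in B$.

The {\em standard tree} $T_*$ has as vertices the elements of $G$ and the cosets $gA_i$. The vertex $g$ is joined to each $gx_j$ and each $gA_i$. We write $\|g\|$ for translation length in $T_*$. Admissible automorphisms preserve the set of hyperbolic elements. Since edge stabilizers are trivial, the axes of noncommuting hyperbolic elements $g,h$ overlap in length at most $\|g\|+\|h\|$.

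\head{Generators.} We call the elements $x_j^{\pm1}$ {\em letters}. Let $S$ consist of the letters together with finite symmetric generating sets $S_i\subset A_i-\{1\}$. By the theorem of Fouxe-Rabinovitch \cite{FR,Gil}, the admissible automorphisms are generated by the following {\em elementary} ones, each of which fixes the remaining factors and letters:

1. Apply to $A_i$ an element of a fixed finite symmetric generating set of $\hat O_i$.

2. Conjugate $A_i$ by an element of $S$.

3. Send $x_j$ to $x_j^{-1}$, or to $x_js$ where $s\in S-\{x_j^{\pm1}\}$.

\noindent Let $G_j$ be the subgroup generated by $S-\{x_j^{\pm1}\}$. An elementary automorphism involves at most two of the $x_j$, and it preserves $G_j$ for all but at most one $j$.

\head{Twist groups.} Put $A=G_1$ and $x=x_1$. The definitions above apply to $A$ as well. An element of $A$ is {\em primitive} if it is the image of a letter under an admissible automorphism of $A$. A {\em seed} of $A$ is an element $zs$, where $z\in A$ is a letter, $s\in(S\cap A)\cup\{1\}$, and $s\neq z^{\pm1}$. Seeds are primitive, and they generate $A$.

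For $a,b\in A$ let $(a,b)\in\Ga$ be the automorphism which fixes $A$ and sends $x$ to $a^{-1}xb$. This embeds $A\times A$ in $\Ga$. We denote the image by $N=U^+\times U^-$. Conjugation by the involution $\iota:x\mapsto x^{-1}$ exchanges the two factors, and we choose the word metric on $\Ga$ to be invariant under this conjugation.

The stabilizer in $\Ga$ of the conjugacy class of $A$ is $P\cup P\iota$, where $P$ is represented by the admissible $\Phi$ with $\Phi(A)=A$ and $\Phi(x)\in AxA$. The group $P$ acts on $U^\pm$ by conjugation, which gives homomorphisms $\alpha^\pm:P\to\Aut(A)$. Explicitly, $\alpha^+$ is the restriction to $A$ of the representative with $\Phi(x)\in xA$, and $\alpha^-$ is the restriction of the one with $\Phi(x)\in Ax$. Thus $\alpha^\pm$ maps onto the admissible automorphisms of $A$ with kernel $U^\mp$, and $\alpha^+(g),\alpha^-(g)$ differ by an inner automorphism. For the decomposition $G=G_j*\langle x_j\rangle$ we use the notation $U_j^\pm,P_j,\alpha_j^\pm$.

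\begin{lemma}\label{comm}
1. $\Comm(U^\pm)=P$.

2. If $p\in A$ is primitive, then $g\in P$ commensurates $\langle(p,1)\rangle$ if and only if $\alpha^+(g)(p)=p^{\pm1}$.

3. The intersection of the groups $\Comm\langle(p,1)\rangle$, over all seeds $p$, contains $U^-$ with finite index.

4. Left translation defines an injection $\Ga\to\QI(\Ga)$.
\end{lemma}
\begin{proof}
Part 2 follows from malnormality. A conjugacy class which misses $A$ is represented by a cyclically reduced word in $x^{\pm1}$ with syllables in $A$, unique up to cyclic permutation. At least one of its syllables $s$ is transformed by $(a,1)$ into $as$, into $sa^{-1}$, or into $asa^{-1}$, with $s\neq1$ in the last case. No $s\neq1$ commutes with a power of every seed. Hence the classes which meet $A$ are exactly those which are periodic under $(p,1)$ for all seeds $p$. They are also exactly those with finite $U^+$-orbit.

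Suppose that $\Phi$ represents an element of $\Comm(U^+)$, or of the intersection in part 3. Then $\Phi^{\pm1}$ preserves this set of classes. The finitely generated groups $\Phi^{\pm1}(A)$ therefore consist of elliptic elements for the splitting $A*\langle x\rangle$, and so they are conjugate into $A$. Thus $\Phi$ lies in $P\cup P\iota$. It lies in $P$, because $P\iota$ exchanges $U^+$ and $U^-$. This gives parts 1 and 3.

If translation by $g$ is at finite distance from the identity, then $g$ centralizes a finite index subgroup of $\Ga$. So $g\in P$, and $\alpha^\pm(g)$ fix a power of each seed. They then fix each seed, and $g=1$.
\end{proof}

\begin{lemma}\label{word}
There is a hyperbolic element $w\in A$ such that $N$ has finite index in the stabilizer in $\Ga$ of the conjugacy class of $w$.
\end{lemma}
\begin{proof}
Choose a list $u_1,\dots,u_m$ of hyperbolic elements of $A$ which includes all seeds and all hyperbolic products of two seeds, and in which cyclically consecutive terms have distinct axes. Extend it periodically. Put
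$$w=u_1^n\cdots u_m^n,\qquad g_1=1,\qquad g_{j+1}=g_ju_j^n,\qquad c_j=g_ju_jg_j^{-1}\qquad(j\in\Z).$$
The elements $c_1,\dots,c_m$ generate $A$. Consecutive segments $[g_j,g_{j+1}]$ in $T_*$ have overlap bounded independently of $n$, and so do the axes of consecutive $c_j$. For large $n$, the axis of $w$ therefore runs in order through long segments of the axes of the $c_j$, and these axes are pairwise distinct. So no two of the $c_j$ commute, and none commutes with $w$.

Let $\Phi$ be admissible with $\Phi(w)=w$, and let $\lambda=\max_j\|\Phi(u_j)\|$. If $p,p'$ are seeds and the axes of $\Phi(p),\Phi(p')$ are disjoint, then their distance is at most $\|\Phi(pp')\|/2\leq\lambda/2$. Hence some point $v\in T_*$ is within $\lambda/4$ of the axes of the images of all seeds. It is then within $2\lambda$ of the axis of each $\Phi(u_j)$. The segment $\sigma_j=[\Phi(g_j)v,\Phi(g_{j+1})v]$ consists of a segment $\sigma_j'$ of length $n\|\Phi(u_j)\|$ in the axis of $\Phi(c_j)$, and two segments of length at most $2\lambda$. So $\sigma_i\cap\sigma_j'$ has length at most $6\lambda$ for $i\neq j$.

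Suppose that $z\in\sigma_j'$ lies on no $\sigma_i$ with $0<|i-j|\leq m$. Then $z$ separates $w^{-1}z\in\sigma_{j-m}$ from $wz\in\sigma_{j+m}$, so $z$ lies on the axis of $w$. Thus $\sigma_j'$ meets this axis in a segment of length at least $n\|\Phi(u_j)\|-12m\lambda$. This length is at most $\|w\|+\lambda$, and $\|w\|\leq Cn$ with $C$ independent of $n$. Therefore $(n-12m-1)\lambda\leq Cn$, and $\lambda\leq2C$ for large $n$.

We may now fix $n$, independently of $\Phi$, so that each $\sigma_j'$ contains two edges $e_j$ and $\Phi(c_j)e_j$ of the axis of $w$. The path $\sigma_1\cup\dots\cup\sigma_m$ has bounded length. After composing $\Phi$ with conjugation by a power of $w$, these edges for $1\leq j\leq m$ lie in a fixed finite segment of the axis. Since edge stabilizers are trivial, there are finitely many possibilities for $\Phi(c_1),\dots,\Phi(c_m)$, and hence for $\Phi|_A$. Automorphisms which agree on $A$ differ by an element of $N\cup N\iota$.
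\end{proof}

We fix such a $w$, conjugated in $A$ so that its axis contains the vertex $1$.

\section{Twisting estimates}\label{twisting}

{\bf Models.} We use a locally finite variant of the spine of the outer space of \cite{GL}. Let $W_i$ be a presentation complex for $A_i$ with generators $S_i$. A {\em model} $Y$ is a finite connected graph with $W_1,\dots,W_k$ attached at distinct {\em labelled} vertices, all other vertices having valence at least $3$, together with a marking. A marking is an isomorphism $G\to\pi_1(Y)$, defined up to conjugation, which takes each $A_i$ to a conjugate of $\pi_1(W_i)$ by an element of $\hat O_i$. Models related by a graph isomorphism respecting labels and markings are identified. Then $\Ga$ acts on the set of models with finite stabilizers and finitely many orbits.

Crushing the copies of the $\tilde W_i$ in the universal cover $\tilde Y$ gives a $G$-tree $T(Y)$. We call the resulting vertices {\em large}. The {\em standard model} $Y_*$ has one unlabelled vertex, $r$ loops, and one edge to each labelled vertex, so that $T(Y_*)=T_*$.

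We consider three kinds of {\em moves}:

1. A {\em collapse} of a forest having at most one labelled vertex in each component.

2. A {\em slide}, which drags each half-edge at a labelled vertex around at most one loop of the corresponding $W_i$.

3. A {\em substitution}, which changes the marking of some $W_i$ by a generator of $\hat O_i$.

\noindent Moves make the set of models into a locally finite $\Ga$-graph. Every elementary automorphism is a composition of moves and their inverses. So $g\mapsto gY_*$ is a quasi-isometry onto a component of this graph.

The trees $T(Y)$ are equivariantly quasi-isometric, so their ends are canonically identified. Their large vertices are identified by means of their stabilizers. The {\em position} of an end $\eta$ at a large vertex $v$ is the vertex of the corresponding copy of $\tilde W_i$ at which the ray from $v$ to $\eta$ starts. Let $\delta_v(\eta,\eta')$ be the word distance between the positions of $\eta$ and $\eta'$. A collapse does not change $\delta_v$, a slide changes it by at most $2$, and a substitution changes it by a bounded factor. Let $\xi$ be the attracting end of $x$.

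\head{The metric on $N$.} From now on $A$ carries the left-invariant metric
$$d(a,a')=d\big((a,1),(a',1)\big)=d\big((1,a),(1,a')\big).$$
It need not be comparable to a word metric on $A$.

\begin{lemma}\label{turning}
There is a constant $K\geq1$ such that if $a,a',b,b',c\in A$ and $c$ lies on the segment $[a,a']\subset T_*$, then
$d(a,c)\leq K\,d\big((a,b),(a',b')\big)$.
\end{lemma}
\begin{proof}
By left invariance we may assume that $a=b=1$, and also that $c\neq1$.

For a model $Y$, let $T_A\subset T(Y)$ be the minimal $A$-invariant subtree. It contains all vertices with nontrivial stabilizer in $A$. Let $\tilde Y_A$ be its preimage in $\tilde Y$, with those copies of the $\tilde W_i$ which have trivial stabilizer in $A$ crushed to points. There is a natural map $\tilde Y\to\tilde Y_A$, which sends each branch leaving $T_A$ to its attaching point. Given two points $e,e'$ of the graph part of $\tilde Y_A$, attach an edge to $\tilde Y_A/A$ between their images. Mark the result so that a lift of the new edge joins $e$ to $xe'$, and erase unlabelled vertices of valence two. This gives a model $Y(e,e')$.

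We choose a reference point $e_Y\in\tilde Y_A$. If $k\geq1$, it is the position of $x_2^{+\infty}$ at the vertex fixed by $A_1$. If $k=0$, it is the center of the three ends $x_2^{\pm\infty},x_3^{+\infty}$. Take the ray in $T(Y)$ from the vertex under $e_Y$ to $\xi$, and lift its closed edges to $\tilde Y$. The image of their union in $\tilde Y_A$ is the {\em track} of $Y$.

Suppose that $Y$ and $Y'$ differ by a move. We claim that for each point $e$ of the track of either model there is a point $e'$ of the track of the other, such that the models obtained by joining these points to the reference points are equal or differ by a move. A collapse maps $T_A$ onto $T_A$ and maps the ray onto the ray. It therefore induces a collapse $\tilde Y_A\to\tilde Y_A'$ which takes $e_Y$ to $e_{Y'}$ and maps the track onto the track. We let $e'$ be the image or a preimage of $e$. A slide or a substitution does not change the tree, and it induces a move of the same kind on $\tilde Y_A/A$. Here we let $e'$ be the corresponding point of the same closed edge of the ray. Under a slide, positions move by at most one generator, so the ends of the new edge undergo a slide as well. This proves the claim.

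Now join $(a',b')Y_*$ to $Y_*$ by a sequence of moves of length at most a constant times $d(1,(a',b'))$. These two models have the same space $\tilde Y_A$. In the first, the ray to $\xi$ leaves $T_A$ at the vertex $a'$, so its track contains $c$. Starting with $e=c$, apply the claim at each step. We get a sequence of models which begins within two moves of $Y_*(c,1)=(c,1)Y_*$. It ends within two moves of $Y_*$, because the track of $Y_*$ is the edge from $e_{Y_*}$ to $1$ (or the point $1$, if $k=0$). So $d(1,c)$ is bounded by an affine function of $d(1,(a',b'))$, and the latter is at least $1$.
\end{proof}

Taking $c=a'$ and using $\iota$, we get
\begin{equation}\label{product}
K^{-1}\max\{d(a,a'),d(b,b')\}\leq d\big((a,b),(a',b')\big)\leq d(a,a')+d(b,b').
\end{equation}

\head{The twisting function.} Fix an end $\zeta\neq w^{\pm\infty}$ of the minimal subtree of $A$. For $g\in\Ga$, project $\zeta$ and $\xi$ to the axis of $w$ in $T(gY_*)$. Let $\tau(g)$ be the signed distance from the first projection to the second, divided by the translation length $\|w\|_g$ of $w$ in this tree.

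\begin{lemma}\label{tau}
1. Up to an additive constant, $\tau(a,b)$ is the coordinate of the projection of $a$ to the axis of $w$ in $T_*$, normalized so that $w^j$ has coordinate $j$.

2. The function $\tau$ is Lipschitz.

3. For every $R$ there is a $D$ such that if $d(g,h)\leq R$ and $d(g,N)\geq D$, then $|\tau(g)-\tau(h)|\leq2$.
\end{lemma}
\begin{proof}
Part 1 holds because in $(a,b)Y_*$ the ray to $\xi$ leaves $T_A$ at $a$.

Let $d(g,h)\leq R$. There is an equivariant quasi-isometry $T(hY_*)\to T(gY_*)$ with constants depending only on $R$. It coarsely preserves segments and centers of triples of ends. In $T(hY_*)$, the projection of $\xi$ lies between those of $w^j\zeta$ and $w^{j+1}\zeta$ for some $j$. Hence
\begin{equation}\label{slow}
|\tau(g)-\tau(h)|\leq1+\kappa/\|w\|_g,\qquad\kappa=\kappa(R).
\end{equation}
This gives part 2. Increase $\kappa$ so that if some $\delta_v(\eta,\eta')$ vanishes in $hY_*$, then it is at most $\kappa$ in $gY_*$.

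Suppose that $\delta_v(w^{-\infty},w^{+\infty})>\kappa$ in $gY_*$ for some large vertex $v$. Then the vertices $w^jv$ lie on the axis of $w$ in both trees. An end $\eta$ cannot project strictly before $v$ in $T(gY_*)$ and strictly after $v$ in $T(hY_*)$, since this would give $\delta_v(\eta,w^{-\infty})=0$ and $\delta_v(\eta,w^{+\infty})\leq\kappa$ in $gY_*$. The same holds for the opposite orientation and for each $w^jv$. If we parametrize both axes so that $w^jv$ has coordinate $j$, the coordinates of the projections of $\xi$ and $\zeta$ therefore change by at most $1$. So $|\tau(g)-\tau(h)|\leq2$. By (\ref{slow}), this inequality also holds if $\|w\|_g\geq\kappa$.

In the remaining case $\|w\|_g$ and all the numbers $\delta_v(w^{-\infty},w^{+\infty})$ are at most $\kappa$. Then $g^{-1}$ takes the conjugacy class of $w$ to the class of a word of bounded length in $S$. So $g$ lies in one of finitely many right cosets of the stabilizer of the class of $w$. By Lemma \ref{word}, $d(g,N)$ is bounded in terms of $R$.
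\end{proof}

\section{Flats and strips in the asymptotic cone}\label{cone}

Fix scaling constants $m_n$, and let $(Q,o)$ be the asymptotic cone of $(A,d)$. By (\ref{product}), the ultralimit of $N$ is a closed bilipschitz copy of $Q\times Q$ in $\C$. Let $A_\omega$ be the group of sequences $a_n\in A$ with $d(1,a_n)=O(m_n)$. It acts transitively on $Q$, and $A_\omega\times A_\omega$ acts isometrically on $\C$. We keep the notation $\tau$ for the induced function on $\C$.

Let $\ga(s)\in Q$ be represented by $w^{\lfloor sm_n\rfloor}$. Since $\tau(\ga(s),b)=s$, this is a bilipschitz line. Its translates under $A_\omega$ are the {\em $w$-lines}.

\begin{lemma}\label{locconst}
The function $\tau$ is locally constant on $\C-(\ga\times Q)$.
\end{lemma}
\begin{proof}
By Lemma \ref{tau}, $\tau$ is locally $(2/R)$-Lipschitz off $Q\times Q$ for every $R$, so it is locally constant there. On $Q\times Q$ it depends only on the first coordinate. If $a,a'\in A$ and $|\tau(a,1)-\tau(a',1)|\geq1$, then $[a,a']$ contains a vertex $w^j$, and $d(a,w^j)\leq Kd(a,a')$ by Lemma \ref{turning}. So this function of the first coordinate is locally constant on $Q-\ga$. Hence $\tau$ takes countably many values on any geodesic segment missing $\ga\times Q$, and it is constant on that segment.
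\end{proof}

\begin{definition}
A {\em strip} $(Z,u,\phi)$ consists of a closed set $Z\subset\C$, a Lipschitz function $u:\C\to\R$ which is locally constant off $Z$, and a flow $\phi:\R\times Z\to Z$ which is a Lipschitz map and satisfies $u\circ\phi_t=u+t$.
\end{definition}

Each $w$-line $\beta$ gives two strips, $\beta\times Q$ and $Q\times\beta$, the flow being translation along $\beta$. The image of a strip under a bilipschitz homeomorphism of $\C$ is a strip.

\begin{definition}
A bilipschitz line $\beta:\R\to Q$ is {\em generic} if there is a Lipschitz function $\tau_\beta:\C\to\R$, locally constant off $\beta\times Q$, such that $\tau_\beta(\beta(s),b)=s$. A {\em generic flat} is a product $E=\beta\times\beta'$ of generic lines.
\end{definition}

All $w$-lines are generic. Choose $y\in A$ which does not preserve the axis of $w$. The axes of $w$ and $ywy^{-1}$ have bounded projections to one another, so $\tau_\ga$ vanishes on $y\ga\times Q$ and $\tau_{y\ga}$ vanishes on $\ga\times Q$. The union of $y\ga([0,\infty))$ with either half of $\ga$ is therefore a generic line, with function
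$$\max(\tau_\ga,0)-\max(\tau_{y\ga},0)\quad\hbox{or}\quad\min(\tau_\ga,0)+\max(\tau_{y\ga},0).$$
After translating, we see that each point of a $w$-line is the intersection of that line with two other generic lines.

We identify a generic flat $E=\beta\times\beta'$ with $\R^2$. The function $\tau_\beta$, and $\tau_{\beta'}$ composed with conjugation by $\iota$, are the coordinates of a Lipschitz retraction $f:\C\to E$. By (\ref{product}), a point within distance $\rho$ of both $\beta\times Q$ and $Q\times\beta'$ is within $3K\rho$ of $E$. Hence for every $z\in\C$,
\begin{equation}\label{onecoord}
\hbox{some coordinate of $f$ is constant on the open ball $B(z,d(z,E)/3K)$.}
\end{equation}

\begin{lemma}\label{flow}
Let $(Z,u,\phi)$ be a strip, $E$ a generic flat, and $E_0\subset E$ a compact set. There is a finite set $\Sigma\subset\R$ with the following property. Each $q_0\in E_0$ with $u(q_0)\notin\Sigma$ has a neighborhood $V$ in $E$ such that $V\subset Z$, and $\phi_t(V)\subset E$ for all sufficiently small $|t|$.
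\end{lemma}
\begin{proof}
Take a round disk $\Delta\subset E$ containing the Euclidean $(\rho+1)$-neighborhood of $E_0$. Here $\rho$ is a large number depending only on the Lipschitz constants involved. Let $\Sigma$ be the set of values $s$ such that $u\equiv s$ on some unit arc of $\partial\Delta$. This set is finite.

Suppose that $s=u(q_0)\notin\Sigma$. By compactness there is an $\eps\in(0,1/4)$ such that $u$ maps no unit arc of $\partial\Delta$ into $[s-2\eps,s+2\eps]$. Let
$$V=\{q\in E\mid |q-q_0|<1,\ |u(q)-s|<\eps\}.$$
Choose $s_-\in(s-2\eps,s-\eps)$ and $s_+\in(s-\eps,s+2\eps)$ outside the countable set $u(E-Z)$. Then $J=\Delta\cap u^{-1}\{s_-,s_+\}$ is a compact subset of $Z$. We claim that
\begin{equation}\label{claim}
q\in V,\ u(q)<s_+\quad\Longrightarrow\quad q\in\phi\big((-\infty,0]\times J\big).
\end{equation}
This says that $q\in Z$ and that the flow line of $q$ meets $E$ at level $s_+$. Since $s_+$ ranges over a dense set, it follows that $\phi_t(V)\subset E$ for $0\leq t<\eps$. Reversing the signs of $u$ and $t$ then completes the proof.

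Let $W=\phi(\R\times J)$, a separable set. Call a number {\em exceptional} if it is the value of a coordinate of $f$ at a point of $W$ near which that coordinate is constant. There are countably many such numbers. The set on the right of (\ref{claim}) is closed, so we may assume that neither coordinate of $q$ is exceptional. We make two observations.

(a) If $z\in W$ and $f(z)=q$, then $z=q$. Indeed, (\ref{onecoord}) forces $z\in E$.

(b) For every $D$ there is a $D'$, depending only on $D$ and the Lipschitz constants, such that if $B\subset W$ has diameter at most $D$ and $d(B,q)\geq D'$, then the convex hull of $f(B)$ misses $q$. Otherwise, for $z\in B$ the point $f(z)$ is within bounded distance of $q$. As $z$ is far from $q$ and $f$ is a Lipschitz retraction, $z$ is far from $E$. By (\ref{onecoord}) one coordinate of $f$ is constant on $B$, with an exceptional value. So $f(B)$ lies in a line missing $q$, a contradiction.

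Suppose now that (\ref{claim}) fails for $q$. Let $X$ be the union of $J$ and the set $\partial\Delta\cap u^{-1}(s_-,s_+)$. The components of the latter are arcs of length at most $1$ with endpoints in $J$. The compact set $X$ misses $q$ and contains the frontier of $\Delta\cap u^{-1}[s_-,s_+]$. So $q$ lies in a bounded component of $E-X$.

For $t\geq0$ define $H_t:X\to E$ to be $f\circ\phi_{-t}$ on $J$, and extend it over each arc by affine interpolation. This is a homotopy, since $f$ and $\phi$ are Lipschitz. By (a), $H_t(J)$ misses $q$. If $e,e'$ are the endpoints of an arc, then for some constant $C$ we have
$$d(\phi_{-t}e,\phi_{-t}e')\leq C,\qquad d(\phi_{-t}e,q)\geq\max\{\rho/C-Ct,\ (t-1)/C\}.$$
If $\rho$ was chosen large enough, (b) shows that the image of the arc misses $q$ for all $t$. For large $t$, (b) also applies to $B=\phi_{-t}(J)$, so $H_t(X)$ lies in a convex set missing $q$. Finally, $H_0$ only replaces short arcs far from $q$ by their chords. Thus the inclusion $X\to E-\{q\}$ is null-homotopic, contradicting Borsuk's theorem.
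\end{proof}

\begin{proposition}\label{onevar}
Let $(Z,u,\phi)$ be a strip, and let $E$ be a product of two $w$-lines. Then:

1. Every compact horizontal or vertical segment in $E$ is a finite concatenation of flow segments and segments on which $u$ is constant.

2. The restriction of $u$ to $E$ depends on only one of the two variables.
\end{proposition}
\begin{proof}
The line containing such a segment $\sigma$ is the intersection of three generic flats. Apply Lemma \ref{flow} to each of them. We get a finite set $\Sigma_\sigma$ such that every point of $\sigma-u^{-1}(\Sigma_\sigma)$ lies in $Z$ and flows within this line for a short time in both directions. So the components of $\sigma-u^{-1}(\Sigma_\sigma)$ are flow segments. A component which contains no endpoint of $\sigma$ runs between distinct levels in $\Sigma_\sigma$. Hence there are finitely many components, and part 1 follows.

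Let $E_0\subset E$ be a rectangle, let $\Sigma$ be as in Lemma \ref{flow}, and let $q\in E_0$ with $u(q)\notin\Sigma$. By part 1, each of the four coordinate rays at $q$ begins with a forward flow segment, a backward flow segment, or a level segment. There is at most one of each of the first two kinds. The flow embeds in $E$ the product of a short interval with the union of short initial pieces of the level segments. So there cannot be three level segments, and there are exactly two. By invariance of domain this embedding is a chart at $q$. The four rays are its coordinate half-axes near $q$, so in their cyclic order the level rays alternate with the flow rays. Thus near $q$ the level set of $u$ is a horizontal or a vertical segment. This holds at each point of $E_0$ at that level. Hence the level set contains a full horizontal or vertical cross-section of $E_0$ through $q$.

Suppose that $u$ is not constant on $E_0$. Then there is such a cross-section, say a vertical one at level $s$. No other level contains a horizontal cross-section. If $u$ were nonconstant on some vertical cross-section, it would take a value outside $\Sigma\cup\{s\}$ at one of its points. That level would contain the whole vertical cross-section, which is absurd. So $u|_{E_0}$ depends only on the first variable. Part 2 follows by exhausting $E$ by rectangles.
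\end{proof}

Let $Q_0\subset Q$ be the set of points which can be joined to $o$ by a finite chain of $w$-lines.

\begin{proposition}\label{horizontal}
Let $\Theta$ be a bilipschitz homeomorphism of $\C$ such that $\tau\circ\Theta$ is not constant on $\ga\times\{o\}$. Then $\Theta(Q_0\times\{o\})\subset Q\times\{q\}$ for some $q\in Q$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{onevar} to the strip $\Theta^{-1}(\ga\times Q)$. It shows that $\ga\times\{o\}$ contains a nondegenerate flow segment $I\times\{o\}$. So $\Theta(a,o)=(h(a),q)$ for $a\in I$, where $h:I\to\ga$ is an embedding.

Let $\beta$ be a $w$-line through $q$. Apply Proposition \ref{onevar} to the flat $\ga\times\beta$ and the strip $\Theta(\ga\times Q)$. The function $\tau\circ\Theta^{-1}$ is injective on $h(I)\times\{q\}$. It therefore depends only on the first variable, and every segment $h(I)\times\{b\}$ is a flow segment. This means that
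$$\Theta^{-1}(h(a),b)=(a,j(b))\qquad(a\in I,\ b\in\beta),$$
where $j:\beta\to Q$ is continuous and $j(q)=o$.

Let $u$ be the function of the strip $Q\times\beta$. Let $\Omega$ be the set of $a\in Q$ such that $u\big(\Theta(a,j(\beta(s)))\big)=s$ for all $s$. It contains $I$. For $c\in A_\omega$, the bilipschitz homeomorphism $\Psi=\Theta\circ(c,1)\circ\Theta^{-1}$ satisfies
$$\Psi(h(a),b)=\Theta(ca,j(b))\qquad(a\in I,\ b\in\beta).$$
If $cI$ meets $\Omega$, then $u\circ\Psi$ is nonconstant on a vertical line of $\ga\times\beta$. By Proposition \ref{onevar}, applied to the strip $\Psi^{-1}(Q\times\beta)$, it depends only on the second variable. So $cI\subset\Omega$. Every $w$-line is covered by overlapping translates of $I$, and hence $Q_0\subset\Omega$.

For $a\in\Omega$, the function $u$ is strictly monotone along the path $b\mapsto\Theta(a,j(b))$. So this path lies in $Q\times\beta$, and its second coordinate is $b$. Now take $b=q$.
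\end{proof}

\section{Rigid subgroups}\label{rigid}

\begin{definition}
A subgroup $H\subset\Ga$ is {\em rigid} if for every $L$ there is an $R$ such that $\theta(H)\sim H$ for every $L$-quasi-isometry $\theta$ of $\Ga$ with $d(\theta(g),g)\leq L$ on $B(1,R)$.
\end{definition}

Conjugates of rigid subgroups are rigid, as one sees by conjugating $\theta$ by a left translation.

\begin{proposition}\label{twistrigid}
The subgroups $U^\pm$ are rigid.
\end{proposition}
\begin{proof}
It suffices to treat $U^-$. Fix $L\geq1$, let $C\geq1$ be a Lipschitz constant for $\tau$, and put $\eps=1/(4K^2CL)$. Choose $y_1,y_2,y_3\in A$ so that the ends $y_iw^{+\infty}$ lie in distinct components of $T_*-\{1\}$.

Let $\theta$ be an $L$-quasi-isometry and $m$ a large integer. Call $t\in A$ {\em good} if the following hold for both $c=1$ and $c=w^m$:

1. $\theta(c,t)$ is within $\eps m$ of $\{c\}\times A$.

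2. There are $z_1,z_2,z_3\in A$, in distinct components of $T_*-\{c\}$, such that $\theta(cy_iw^m,t)$ is within $\eps m$ of $\{z_i\}\times A$.

\noindent We claim that if $m$ is large enough, depending only on $L$, then $ts$ is good whenever $t$ is good and $s\in S\cap A$.

Otherwise there are counterexamples $\theta_n,t_n,s_n$ with $m_n\to\infty$. Left translations by $U^-$ preserve the sets $\{z\}\times A$. Composing with them on both sides, we may assume that $t_n=1$ and $d(1,\theta_n(1))\leq\eps m_n$. Let $\Theta$ be the induced homeomorphism of the cone. By condition 1, the values of $\tau\circ\Theta$ at $(\ga(0),o)$ and $(\ga(1),o)$ are within $C\eps$ of $0$ and $1$. By Proposition \ref{horizontal}, we have $\Theta(a,o)=(h(a),q)$ on $Q_0$, where $h$ is an $L$-bilipschitz embedding.

Let $c_n$ be $1$ or $w^{m_n}$. Let $c,p_i,z_i\in Q$ be represented by $c_n$, by $c_ny_iw^{m_n}$, and by the elements $z_{i,n}$ of condition 2. The segments of $w$-lines from $c$ to the $p_i$ lie in $Q_0$. By Lemma \ref{turning} they meet pairwise only at $c$, so they form a tripod. We have
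$$d(h(c),c)\leq K\eps,\qquad d(h(p_i),z_i)\leq K\eps,\qquad d(h(p_i),h(c))\geq1/(CL).$$
Hence $K\,d(h(p_i),z_i)<d(h(p_i),c)$. Represent $h(p_i)$ by elements $z_{i,n}'\in A$. By Lemma \ref{turning}, for almost all $n$ the segment $[z_{i,n}',z_{i,n}]$ misses $c_n$. So the $z'_{i,n}$ lie in distinct components of $T_*-\{c_n\}$. The sequence $s_n$ represents $o$, so $\theta_n(c_ny_iw^{m_n},s_n)$ is within $\eps m_n$ of $\{z_{i,n}'\}\times A$ for almost all $n$. Thus $s_n$ satisfies condition 2.

Next, every path in $Q$ from $h(p_i)$ to $h(p_l)$, $i\neq l$, passes through $c$. If not, subdivide it into steps which are short compared with its distance from $c$. By Lemma \ref{turning}, representatives of consecutive subdivision points lie in the same component of $T_*-\{c_n\}$ for almost all $n$, a contradiction. So $c$ lies in the image under $h$ of the union of any two legs of the tripod. Therefore $h(c)=c$, and $s_n$ satisfies condition 1 for almost all $n$. This contradiction proves the claim.

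Fix a large $m$ for which the claim holds and $\eps m\geq L$. If $\theta$ is within $L$ of the identity on a sufficiently large ball, then $t=1$ is good. So every $t\in A$ is good, and $\theta(U^-)$ lies in the $\eps m$-neighborhood of $U^-$. The same argument for a quasi-inverse gives $\theta(U^-)\sim U^-$.
\end{proof}

For a quasi-isometry $\theta$ and $g\in\Ga$, put $\theta_g(h)=\theta(g)^{-1}\theta(gh)$.

\begin{lemma}\label{finite}
Let $H$ be rigid. Then:

1. As $\theta$ ranges over the $L$-quasi-isometries fixing $1$, the sets $\theta(H)$ fall into finitely many $\sim$-classes.

2. If $\theta$ is any quasi-isometry with $\theta(H)\sim H$, then $\theta(\Comm(H))\sim\Comm(H)$.
\end{lemma}
\begin{proof}
These quasi-isometries have only finitely many restrictions to a given ball. If $\theta$ and $\theta'$ agree on a large ball, apply rigidity to $\theta$ followed by a quasi-inverse of $\theta'$. We get $\theta(H)\sim\theta'(H)$, which proves part 1.

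In part 2 we have $\theta_g(H)\sim\theta(g)^{-1}H$ for $g\in\Comm(H)$. By part 1, the elements $\theta(g)$ lie in finitely many right cosets of $\Comm(H)$, and hence in a finite neighborhood of $\Comm(H)$. The same applies to a quasi-inverse.
\end{proof}

We say that $H$ is {\em $\theta$-fixed} if it is rigid and $\theta(H)\sim H$. Note that $gHg^{-1}$ is $\theta$-fixed if and only if $H$ is $g^{-1}\theta g$-fixed. Lemma \ref{finite} and the remarks in section \ref{geom} give:

\begin{corollary}\label{closure}
The class of rigid subgroups, and the class of $\theta$-fixed subgroups, are closed under commensurability, finite intersections, and passage to the commensurator.
\end{corollary}

\begin{corollary}\label{cyclic}
If $p\in A$ is primitive, then $\langle(p,1)\rangle$ and $\langle(1,p)\rangle$ are rigid.
\end{corollary}
\begin{proof}
By conjugation it suffices to treat $(x_2,1)$. Write $A=A'*\langle x_2\rangle*\langle x_3\rangle$, where $A'$ is generated by the other elements of $S\cap A$. Put $B_1=A'*\langle x_2\rangle$ and $B_2=x_3A'x_3^{-1}*\langle x_2\rangle$. The stabilizer of the conjugacy class of $B_i*\langle x\rangle$ is conjugate to $P\cup P\iota$. It is rigid, since $P=\Comm(U^+)$. By malnormality it meets $U^+$ in $B_i\times\{1\}$. Finally $B_1\cap B_2=\langle x_2\rangle$.
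\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{uc}}\label{proofs}

{\bf Sketch of the proof of Theorem \ref{uc}.} If $\theta$ is close to the identity on a large enough ball, then any given finite family of rigid subgroups is $\theta$-fixed. We enlarge this family using only Corollary \ref{closure}, which involves no further constants. First we pass from the twists by seeds to all primitive twists in one twist group. Then we pass from $r-1$ of the decompositions $G=G_j*\langle x_j\rangle$ to the remaining one. An elementary automorphism changes at most one $G_j$, so this reaches all conjugates of the twist groups.

\begin{lemma}\label{staudt}
Suppose that $U^+$ is $\theta$-fixed, and that $\langle(p,1)\rangle$ is $\theta$-fixed for every seed $p$. Then $\langle(p,1)\rangle$ is $\theta$-fixed for every primitive $p\in A$.
\end{lemma}
\begin{proof}
Call a subgroup $B\subset A$ {\em known} if $B\times\{1\}$ is $\theta$-fixed, and call an element known if it generates a known subgroup. The intersection of two known subgroups is known.

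{\em Step 1. If known primitive elements $p_1,\dots,p_l$ generate a proper free factor $B$ of $A$, then $B$ is known.}
By Lemma \ref{comm}, the group
$$H=\{g\in P\mid \alpha^+(g)\hbox{ is the identity on }B\}$$
has finite index in $P\cap\bigcap_i\Comm\langle(p_i,1)\rangle$, so it is $\theta$-fixed. It suffices to show that $\Comm(H)\cap U^+=B\times\{1\}$. The right side centralizes $H$. Conversely, suppose that $(a,1)$ commensurates $H$. Write $A=B*B'$, and take $g\in H$ such that $\alpha^+(g)$ conjugates $B'$ by $p_1$. This automorphism is admissible, since each $A_i$ is conjugate into $B$ or $B'$. Some positive power of $g$ lies in $(a,1)H(a,1)^{-1}$, so a positive power of $\alpha^+(g)$ fixes $aBa^{-1}$. By normal forms its fixed subgroup is $B$. Hence $a\in B$.

{\em Step 2. Let $t\in A$ be a letter, let $S_t=(S\cap A)-\{t^{\pm1}\}$, and let $A_t=\langle S_t\rangle$. Then $qt$ is known for every $q\in A_t$.}
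Let $V=\{q\in A_t\mid qt\hbox{ is known}\}$. It contains $1$ and $S_t$. We will use the following rule. Let $q\in A_t$ and $q_1,q_2\in V$. Suppose that the elements $p_i=qq_i^{-1}$ are seeds or inverses of seeds, and that $\langle p_1\rangle\cap\langle p_2\rangle=1$. Then $q\in V$. Indeed, the groups $\langle p_i,q_it\rangle=\langle p_i\rangle*\langle qt\rangle$ are known by Step 1, and their intersection is $\langle qt\rangle$.

Suppose that $q\in V$ and $S_tq\subset V$, and let $a\in S_t$. Since $r\geq4$, there is a letter $z\in S_t$ with $a\neq z^{\pm1}$. The rule, with $q_1=q$ and $q_2=aq$, gives $z^{\pm1}aq\in V$. For any other $b\in S_t$, the rule with $q_1=zaq$ and $q_2=z^{-1}aq$ gives $baq\in V$. So $aq\in V$ and $S_taq\subset V$. By induction $V=A_t$.

{\em Step 3. Conclusion.} The group $A_t$ is generated by seeds, so it is known. If $p$ is primitive in $A_t$, then $\langle p\rangle=\langle pt,t\rangle\cap A_t$ is known by Steps 1 and 2.

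Let $\varphi$ be an elementary automorphism of $A$. Since $r-1\geq3$, it fixes some letter $t$ and preserves $A_t$. So the image of a seed under $\varphi$ is primitive in $A_t$, or else, up to inversion, has the form $qt^{\pm1}$ with $q\in A_t$. In either case it is known. Hence the hypotheses of the lemma hold for $g^{-1}\theta g$ whenever $g\in P$ and $\alpha^+(g)=\varphi$. By induction, the images of seeds under all admissible automorphisms of $A$ are known.
\end{proof}

We call an index $j$ {\em complete} for $\theta$ if the groups $U_j^\pm$, and their cyclic subgroups corresponding to primitive elements of $G_j$, are all $\theta$-fixed.

\begin{lemma}\label{last}
If all indices but possibly one are complete for $\theta$, then all are.
\end{lemma}
\begin{proof}
Suppose that $2,\dots,r$ are complete. Let $p$ be a seed of $A=G_1$. As $r\geq4$, there is a $j\geq2$ such that $p$ lies in $B=G_1\cap G_j$. The twist $(p,1)$ belongs to $P_j$, and both $\alpha_j^+$ and $\alpha_j^-$ send it to its restriction to $G_j=B*\langle x\rangle$.

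The seeds of $B$ and the element $x^{-1}px$ are primitive in $G_j$. Let $H$ be the group of $g\in P_j$ such that $\alpha_j^+(g)$ and $\alpha_j^-(g)$ fix all of them. By Lemma \ref{comm} and Corollary \ref{closure}, $H$ is $\theta$-fixed. An automorphism of $G_j$ which fixes $B$ sends $x$ to $bx^{\pm1}b'$. If it also fixes $x^{-1}px$, it must send $x$ to $p^nx$ for some $n$. For $g\in H$, the automorphisms $\alpha_j^\pm(g)$ differ by an inner automorphism fixing $B$, so they are equal. Since $(\alpha_j^+,\alpha_j^-)$ is injective, $H=\langle(p,1)\rangle$.

Thus $\langle(p,1)\rangle$, and likewise $\langle(1,p)\rangle$, is $\theta$-fixed for every seed $p$. By part 3 of Lemma \ref{comm}, $U^-$ and $U^+$ are $\theta$-fixed. Now apply Lemma \ref{staudt} and its analog for $U^-$.
\end{proof}

\head{The proof of Theorem \ref{uc}.} By Proposition \ref{twistrigid} and Corollary \ref{cyclic}, we can choose $R$ so that the groups $U_j^\pm$ and their cyclic subgroups generated by seeds are $\theta$-fixed. By Lemma \ref{staudt}, all indices are complete for $\theta$.

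Let $s\in\Ga$ be elementary. If $s$ preserves $G_j$, then conjugation by $s$ permutes the subgroups in the definition of completeness of $j$, so $j$ is complete for $s^{-1}\theta s$. By Lemma \ref{last}, all indices are complete for $s^{-1}\theta s$. By induction the same holds for $g^{-1}\theta g$, for every $g\in\Ga$.

Let $H_1,\dots,H_l$ be the groups $\langle(p,1)\rangle$ and $\langle(1,p)\rangle$, where $p$ is a seed of $A$. We have shown that $\theta(gH_i)\sim gH_i$, that is,
$$\theta_g(H_i)\sim\theta(g)^{-1}gH_i\qquad\hbox{for all $g\in\Ga$.}$$
By Lemma \ref{finite}, $\theta(g)^{-1}g$ lies in a finite union of left cosets of $\Comm(H_i)$ which depends only on $L$. By part 3 of Lemma \ref{comm}, $\bigcap_i\Comm(H_i)$ is commensurable with $U^-\cap U^+$, so it is finite. Hence $\theta(g)^{-1}g$ lies in a finite set depending only on $L$. \qed

\head{The proof of Theorem \ref{main}.} Let $\rho:\Lambda\to\Ga$ be a quasi-isometry with quasi-inverse $\bar\rho$. After a bounded change, both take $1$ to $1$. The maps $\rho\circ\lambda\circ\bar\rho$, $\lambda\in\Lambda$, have uniform quasi-isometry constants, and they define a homomorphism $\psi:\Lambda\to\QI(\Ga)$. The maps
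$$\chi_\lambda=\rho(\lambda)^{-1}\circ\rho\circ\lambda\circ\bar\rho$$
fix $1$, so they have finitely many restrictions to any ball. By Theorem \ref{uc}, two of them which agree on a sufficiently large ball are at finite distance. So they represent finitely many elements of $\QI(\Ga)$.

Regard $\Ga$ as a subgroup of $\QI(\Ga)$, using Lemma \ref{comm}. We have shown that $\rho(\lambda)^{-1}\psi(\lambda)$ takes finitely many values. Hence $\Lambda_0=\psi^{-1}(\Ga)$ has finite index in $\Lambda$, and the homomorphism $\psi:\Lambda_0\to\Ga$ is at finite distance from $\rho$. Being a quasi-isometry, it has finite kernel and finite index image. This proves part 2.

When $\Lambda=\Ga$, each element of the kernel centralizes a finite index subgroup of $\Ga$. It is therefore trivial, by part 4 of Lemma \ref{comm}. This proves part 1. \qed

\section{Applications}\label{appl}

{\bf Mapping class groups of $3$-manifolds.} Let $M$ be a closed orientable $3$-manifold. Then $\Mod(M)$ is finitely presented \cite{HMc}, and the natural map $\Mod(M)\to\Out(\pi_1M)$ has finite kernel and finite index image \cite{McC}. The hypotheses on the prime summands in these papers hold by geometrization; see also \cite[\S2]{HWa} for the kernel and \cite[\S4]{BT} for the image. Each $S^2\times S^1$ summand contributes an infinite cyclic Grushko factor to $\pi_1M$. So Corollary \ref{3mfd} follows from Theorem \ref{main}.

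\head{Locally compact groups.} Let $\Lambda$ be a compactly generated locally compact group quasi-isometric to $\Ga$. Then $\Lambda$ has a compact open normal subgroup, and Theorem \ref{main} applies to the quotient.

To see this, give $\Lambda$ the word metric of a compact generating neighborhood of $1$, and define $\psi$ as in the proof of Theorem \ref{main}. That proof shows that the kernel of $\psi$ is bounded. Elements sufficiently close to $1$ move each point of the finite set $\bar\rho(B(1,R))$ by at most $1$, so they lie in the kernel by Theorem \ref{uc}. The kernel is thus open and compact.

\head{Free groups.} When $k=0$, Farb and Handel \cite{FH} proved that every isomorphism between finite index subgroups of $\Out(F_r)$, $r\geq4$, is the restriction of an inner automorphism. In this case part 1 of Theorem \ref{main} says that every quasi-isometry is at finite distance from a left translation.

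\end{document}
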